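# Weyl's law without Courant's logarithm on arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the remainder in Weyl's law for the Dirichlet Laplacian on any open set Ω ⊂ ℝⁿ of finite measure is at most $C_n\lambda^n$ times the volume of the inner boundary layer of width $1/\lambda$. In particular, the remainder is $O(\lambda^{n-1})$ on every bounded Lipschitz domain. This is the optimal order, and it removes the logarithm from Courant's estimate of 1920. The same bound holds for homogeneous constant-coefficient elliptic forms of any order and, on Lipschitz domains, for Neumann, mixed and intermediate boundary conditions. The proof replaces the rough boundary by a "strange term" added to a reference operator, as in boundary homogenization.

## 1. Introduction

Let Ω ⊂ ℝⁿ be open and of finite measure. Put
$$d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega),\qquad \mu(r)=|\{x\in\Omega: d(x)<r\}|.$$
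Let $N(\lambda)$ be the number of Laplace eigenvalues below $\lambda^2$, and let $\omega_n$ be the volume of the unit ball. The Weyl remainder is $N(\lambda)-(2\pi)^{-n}\omega_n|\Omega|\lambda^n$.

### 1.1. Previous results

Courant [C] obtained the remainder $O(\lambda^{n-1}\log\lambda)$ by Dirichlet–Neumann bracketing. For smooth boundaries the logarithm was removed by wave equation methods; see Seeley [S] and Ivrii [I1], and [SV] for higher order operators. Bronstein and Ivrii [BI, I2] lowered the boundary regularity to $C^1$ with a Dini-type condition.

For rougher boundaries, the best results I know are the following.

* Lapidus [L] proved $O(\lambda^{n-1}\log\lambda)$ for bounded sets with $\mu(r)=O(r)$.
* Netrusov and Safarov [NS, Theorem 1.8] bounded the Dirichlet remainder on every bounded domain by
$$C_n\lambda^{n-1}\int_0^\lambda\mu(1/t)\,dt. \tag{1.1}$$
On Lipschitz domains this is of order $\lambda^{n-1}\log\lambda$, as is their Neumann bound. Jiang and Lin [JL] recently gave explicit bracketing estimates for Lipschitz domains.
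* Frank and Larson [FrL] proved two-term asymptotics on Lipschitz domains for Riesz means of every order $\gamma>0$. For the counting function ($\gamma=0$), their pointwise error is $\lambda^{n-1}/d(x)$, which again integrates to a logarithm.

There is also very recent work on simply connected planar domains. Tang and Wang [TW] announced Pólya's inequality, which is a one-sided bound on the remainder. The preprint [E] gives an exact Weyl formula for rectifiable Jordan domains. I have not seen the full text of [E], and I claim no priority for the Dirichlet Laplacian on such domains.

The problem settled here is whether Courant's logarithm is needed for rough boundaries. It is not needed in any dimension.

### 1.2. Results

Fix $m\ge1$ and a constant real symmetric positive definite matrix $A=(A_{\alpha\beta})_{|\alpha|=|\beta|=m}$. Set
$$Q(u)=\sum A_{\alpha\beta}\int_\Omega\partial^\alpha u\,\overline{\partial^\beta u},\qquad a(\xi)=\sum A_{\alpha\beta}\xi^{\alpha+\beta},\qquad c_A=(2\pi)^{-n}|\{a<1\}|.$$
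Let $V$ be a closed subspace with $H_0^m(\Omega)\subset V\subset H^m(\Omega)$. Let $N_V(\lambda)$ be the maximal dimension of a subspace of $V$ on which $Q(u)-\lambda^{2m}\|u\|^2$ is negative definite. In the settings below, this is the number of eigenvalues smaller than $\lambda^{2m}$. The Laplacian corresponds to $m=1$ and $A=I$.

**Theorem 1.** There is $C=C(n,m,A)$ such that, for every open set Ω ⊂ ℝⁿ of finite measure, every $\lambda>0$ and $V=H_0^m(\Omega)$,
$$\big|N_V(\lambda)-c_A|\Omega|\lambda^n\big|\le C\lambda^n\mu(1/\lambda). \tag{1.2}$$

**Theorem 2.** Suppose in addition that there is a linear extension operator which maps $H^j(\Omega)$ to $H^j(\mathbb R^n)$ with norm at most $C_E$ for $j=0,\dots,m$. Then (1.2) holds for every $V$ and every $\lambda\ge1$, with $C=C(n,m,A,C_E)$.

Thus the integrand in (1.1) may be replaced by its smallest value.

**Corollary.**

1. If $\mu(r)=O(r)$, the Dirichlet remainder is $O(\lambda^{n-1})$.
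2. If Ω is bounded and Lipschitz, then $N_V(\lambda)=c_A|\Omega|\lambda^n+O(\lambda^{n-1})$, uniformly in $V$. This includes the Dirichlet and Neumann Laplacians, and the polyharmonic operators on $H^m\cap H_0^k$.
3. If Ω is bounded and convex, the remainder for the Dirichlet Laplacian is at most $C_n\mathcal H^{n-1}(\partial\Omega)\lambda^{n-1}$ in absolute value, for all $\lambda>0$.

Part 1 is immediate. Part 2 uses $\mu(r)=O(r)$ and Stein's extension operator [St, Ch. VI], which is bounded on every $H^j$. Part 3 uses $\mu(r)\le r\mathcal H^{n-1}(\partial\Omega)$ for convex sets.

For the Dirichlet and Neumann Laplacians with $n\ge2$, the order in part 2 is optimal on *every* bounded Lipschitz domain. A remainder $o(\lambda^{n-1})$ would, after integration, contradict the nonzero second term for Riesz means in [FrL, Theorem 1.1].

The proof goes through a sharp Szegő theorem. Let $\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n$, with normalized measure $|\cdot|_{\mathbb T}$, and write $\hat u(\xi)=\sum_k u(k)e^{-ik\cdot\xi}$. For a function $p$ on $\mathbb T^n$, let $p(D)$ be the corresponding Fourier multiplier on $\ell^2(\mathbb Z^n)$.

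For a finite set Λ ⊂ ℤⁿ, let $P=1_\Lambda$ and $P^\perp=1-P$, and let $T(p)=Pp(D)P$ act on $\ell^2(\Lambda)$. Let ∂Λ be the set of points of Λ that have a nearest neighbour outside Λ. We write $n_-$ for the number of negative eigenvalues. A smooth real function $p$ is *regular* if $\nabla p\neq0$ on $\{p=0\}$.

**Theorem 3.** If $p$ is regular, then for every finite Λ ⊂ ℤⁿ,
$$\big|n_-(T(p))-\#\Lambda\,|\{p<0\}|_{\mathbb T}\big|\le C_p\,\#\partial\Lambda .$$

For banded Toeplitz matrices in one dimension, a bound of this type appears in [ZZTA].

### 1.3. The idea and its sources

Our argument has a parallel in the work of Ferraresso and Lamberti [FeL] on the polyharmonic Babuška paradox, which builds on Arrieta and Lamberti [AL]. They compare a domain with an oscillating boundary to a reference problem, using transplantation maps in both directions whose errors live in a boundary layer. The whole effect of the oscillation is one extra boundary term in the energy, the *strange term*. Its coefficient may be zero, finite or infinite.

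A similar term appears here at the scale of one wavelength. For an arbitrary boundary the strange term cannot be computed, but it can be bounded from both sides. Two transplantation maps trap $N_V$, up to admissible errors, between the negative indices of
$$T(p)+Kw^2\quad\text{and}\quad T(p)-Kw^2,$$
where $w$ is a weight concentrated near the boundary (Section 4). Such a term changes the index by at most a constant times the size of the boundary (Section 2). We then compute the index of $T(p)$ by cutting and pasting in frequency space (Section 3).

Several classical tools enter:

* the weak-type bound for triangular truncation [GK];
* local factorization of the symbol, as in Agmon–Hörmander [AH];
* the rotation used for excision in index theory;
* a trace estimate of Laptev and Safarov [LS];
* IMS localization.

## 2. Stability under strange terms

In Sections 2 and 3, Λ is finite and nonempty, and Γ ⊂ ℤⁿ is a finite set containing ∂Λ. Put
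$$M=\#\Gamma,\qquad w(x)=(1+\operatorname{dist}(x,\Gamma))^{-n}\quad(x\in\mathbb R^n).$$
Then $0<w\le1$ and
$$\sum_{k\in\mathbb Z^n}w(k)^2\le\sum_{\gamma\in\Gamma}\sum_k(1+|k-\gamma|)^{-2n}\le CM. \tag{2.1}$$
**Constants never depend on Λ or Γ.**

A *regular family* is a family of regular symbols $p_\tau$, jointly smooth in $(\tau,\xi)$, with τ ranging over a compact subset of a Euclidean space. By the implicit function theorem, near any zero $(\tau^0,\xi^0)$ there is a coordinate $\xi_l$ such that
$$p_\tau(\xi)=e_\tau(\xi)\,(\xi_l-b_\tau(\xi')),\qquad e_\tau\ne0. \tag{2.2}$$
Here $\xi'$ denotes the other coordinates, and $e$ and $b$ are jointly smooth.

We say that Γ *separates* two sets $X,Y$ if
$$\operatorname{dist}(x,\Gamma),\ \operatorname{dist}(y,\Gamma)\le|x-y|+\sqrt n\qquad(x\in X,\ y\in Y).$$
For example, Γ separates Λ and ℤⁿ∖Λ, because a shortest lattice path from one set to the other meets ∂Λ.

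**Lemma 2.1.** Let $S$ act between two spaces, each of which is $\ell^2(\mathbb Z^n)$ or $L^2(\mathbb R^n)$. Suppose its kernel satisfies $|S(x,y)|\le C_0(1+|x-y|)^{-3n-1}$. Then:

(a) $wSw^{-1}$ and $w^{-1}Sw$ have norm at most $C_nC_0$.

(b) If Γ separates $X$ and $Y$, then $w^{-1}1_XS1_Yw^{-1}$ has norm at most $C_nC_0$.

*Proof.* We always have $w(x)/w(y)\le(1+|x-y|)^n$. On $X\times Y$ we have $w(x)^{-1}w(y)^{-1}\le C(1+|x-y|)^{2n}$. Apply Schur's test. ∎

Write $\|S\|_{1,\infty}=\sup_k k\,s_k(S)$, where $s_k$ are the singular values. This is a quasi-norm, it is bounded by the trace norm $\|S\|_1$, and $\|SS'\|_{1,\infty}\le\|S\|_{1,\infty}\|S'\|$. The next lemma is classical [GK]; we include a proof.

**Lemma 2.2.** Let $G$ be a trace class operator on $\ell^2(\mathbb Z;\mathcal H)$, where $\mathcal H$ is a separable Hilbert space. Let $\triangle G$ be obtained by keeping only the blocks $G_{ts}$ with $s<t$. Then $\|\triangle G\|_{1,\infty}\le C\|G\|_1$, with an absolute constant.

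*Proof.* Compress by finite rank projections that respect the blocks and increase to the identity. This reduces the claim to finite block matrices. Splitting $G$ into four positive matrices and adding $\varepsilon I$, we may assume $G>0$.

Choose orthonormal bases that diagonalize the diagonal blocks. Then $G=L+G_0+L^*$, where $L=\triangle G$ and $G_0$ is diagonal. Put $X=i(L-L^*)$.

For Hermitian $S$, the eigenvalues of $S+iG$ lie in the open upper half-plane. The sum of their arguments, taken in $(0,\pi)$, equals $\sum_j\arg(\sigma_j+i)$, where $\sigma_j$ are the eigenvalues of $G^{-1/2}SG^{-1/2}$. Indeed, both sums are continuous in $S$, they agree modulo $2\pi$ by taking determinants, and they agree at $S=0$. In particular, the sum is at least $\frac\pi2n_-(S)$.

For $r>0$, both matrices $r\pm X+iG$ are triangular, with eigenvalues $r+i(G_0)_{jj}$. Hence
$$\tfrac\pi2\,n_-(r\pm X)\le \operatorname{Tr}G/r .$$
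So $\|X\|_{1,\infty}\le\frac4\pi\operatorname{Tr}G$. Since $2L=G-G_0-iX$, the lemma follows. ∎

**Proposition 2.3.** If $p$ is regular and $K\ge1$, then
$$n_-(T(p)-Kw^2)-n_-(T(p)+Kw^2)\le CKM.$$
The constant is uniform over regular families.

*Proof. Step 1.* We construct an operator $\mathcal G$ on $\ell^2(\mathbb Z^n)$ such that
$$\|\mathcal G\|_{1,\infty}\le CM,\qquad wu=\mathcal G\,w^{-1}p(D)u\quad\text{for all finitely supported }u. \tag{2.3}$$

Take a finite smooth partition of unity $\{\chi_j\}$ on $\mathbb T^n$ such that, near each $\operatorname{supp}\chi_j$, either $p\ne0$ or a factorization (2.2) holds. Put $g=w^{-1}p(D)u$ and $u_j=\chi_j(D)u$. These sequences decay rapidly.

In the first case, let $r_j=\chi_j/p$. Then
$$wu_j=w^2\,(w^{-1}r_j(D)w)\,g .$$
The operator acting on $g$ has trace norm at most $CM$, by (2.1) and Lemma 2.1(a).

In the second case, extend $b$ from the projection of $\operatorname{supp}\chi_j$ to a real measurable function on $\mathbb T^{n-1}$. The symbol
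$$r_j=\chi_j\,\frac{e^{i\xi_l}-e^{ib(\xi')}}{p}$$
is smooth. View sequences as functions of $t=k_l\in\mathbb Z$ with values in $\mathcal H=\ell^2(\mathbb Z^{n-1})$. Let $w_t$ be multiplication by $w$ on the slice $t$, and let $U=e^{ib(D')}$, which is unitary on $\mathcal H$. With $g_j=(w^{-1}r_j(D)w)g$, we have
$$u_j(t+1)-Uu_j(t)=w_tg_j(t).$$
Since $u_j(t)\to0$ as $t\to-\infty$, iteration gives
$$w_tu_j(t)=\sum_{s<t}(w_tU^{t-1})(w_sU^s)^*g_j(s).$$
Thus $wu_j=\triangle(F_1F_0^*)\,g_j$, where $F_i:\mathcal H\to\ell^2(\mathbb Z;\mathcal H)$ is given by $F_iy=(w_tU^{t-i}y)_t$.

Each $F_i$ has squared Hilbert–Schmidt norm $\sum_kw(k)^2\le CM$. By Lemma 2.2, $\|\triangle(F_1F_0^*)\|_{1,\infty}\le CM$. Summing over $j$ proves (2.3).

In a regular family, the same partition works for all parameters near a given one, and the $r_j$ have uniformly bounded derivatives. Compactness gives a uniform constant.

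*Step 2.* The left side of the proposition is the number $\nu$ of eigenvalues of $w^{-1}T(p)w^{-1}$ in $[-K,K)$. So there is a $\nu$-dimensional space of $u\in\ell^2(\Lambda)$ on which
$$\|w^{-1}Pp(D)u\|\le K\|wu\|.$$
Lemma 2.1(b) gives $\|w^{-1}P^\perp p(D)u\|\le C\|wu\|$. Therefore $g=w^{-1}p(D)u$ satisfies
$$\|g\|\le(K+C)\|wu\|=(K+C)\|\mathcal Gg\|.$$
The map $u\mapsto g$ is injective by (2.3). If $\nu\geq1$, it follows that $(K+C)^{-1}\le s_\nu(\mathcal G)\le CM/\nu$. ∎

## 3. Proof of Theorem 3

Take Γ = ∂Λ and define
$$R(p)=n_-(T(p))-\#\Lambda\,|\{p<0\}|_{\mathbb T}.$$
We show that smooth averages of $R(p-E)$ over $E$ are $O(M)$, and that $R(p-E)=R(p)+O(M)$ for small $E$.

Conjugation by $e^{ik\cdot\xi^0}$ commutes with $P$. This gives the exact identity
$$R(p(\cdot-\xi^0))=R(p)\qquad(\xi^0\in\mathbb T^n). \tag{3.1}$$

**Lemma 3.1 (averaging; cf. [LS]).** For smooth real $p$ and $\psi\in C_c^\infty(\mathbb R)$,
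$$\Big|\int\psi(E)R(p-E)\,dE\Big|\le CM .$$
The constant depends only on $n$, ψ and bounds for finitely many derivatives of $p$.

*Proof.* Let $F(y)=\int_y^\infty\psi$. Let $v_j$ be an orthonormal eigenbasis of $T(p)$, with eigenvalues $\nu_j$. The integral equals
$$\operatorname{Tr}F(T(p))-\operatorname{Tr}PF(p(D))P=\sum_j\big(F(\nu_j)-\langle F(p(D))v_j,v_j\rangle\big).$$
The spectral measure of $p(D)$ at $v_j$ has mean $\nu_j$ and variance $\|P^\perp p(D)v_j\|^2$. By Taylor's formula, the sum is bounded in modulus by
$$\tfrac12\|F''\|_\infty\|P^\perp p(D)P\|_{HS}^2 .$$
By Lemma 2.1(b), $P^\perp p(D)P=wSw$ with $\|S\|\le C$. Now use (2.1). ∎

Write $p\sim q$ on a set if $\operatorname{sgn}p=\operatorname{sgn}q$ there, with $\operatorname{sgn}0=0$. If $p,q$ are regular and $p\sim q$ on an open set, then (2.2) shows that $p/q$ extends to a smooth positive function on that set. In regular families, the ratio, its reciprocal and their derivatives are uniformly bounded on compact subsets.

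**Lemma 3.2 (cut and paste).** Let $\mathbb T^n=U_1\cup U_2$ be an open cover. Let $p_1,p_2,q_1,q_2$ be regular, with
$$p_1\sim q_1,\ \ p_2\sim q_2\ \text{ on }U_1,\qquad p_1\sim q_2,\ \ p_2\sim q_1\ \text{ on }U_2 .$$
Then
$$R(p_1)+R(p_2)=R(q_1)+R(q_2)+O(M).$$
For a fixed cover, this is uniform over regular families.

*Proof.* Choose smooth real $\phi_1,\phi_2$ with $\operatorname{supp}\phi_i\subset U_i$ and $\phi_1^2+\phi_2^2=1$. Define the smooth matrix symbol
$$c=\begin{pmatrix}\phi_1\sqrt{p_1/q_1}&-\phi_2\sqrt{p_2/q_1}\\ \phi_2\sqrt{p_1/q_2}&\phi_1\sqrt{p_2/q_2}\end{pmatrix}.$$
Let $\mathbf p=\operatorname{diag}(p_1,p_2)$ and $\mathbf q=\operatorname{diag}(q_1,q_2)$. Then $\mathbf p=c^*\mathbf qc$. Indeed, the diagonal entries of $c^*\mathbf qc$ are $(\phi_1^2+\phi_2^2)p_i$. The off-diagonal entry is supported in $U_1\cap U_2$, where it equals
$$\phi_1\phi_2\sqrt{p_1p_2}\,(\operatorname{sgn}q_2-\operatorname{sgn}q_1)=0 .$$

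Writing symbols for their multipliers, we have
$$T(\mathbf p)-T(c)^*T(\mathbf q)T(c)=Pc^*P^\perp\mathbf qcP+Pc^*P\mathbf qP^\perp cP .$$
By both parts of Lemma 2.1, the right side equals $wSw$ with $\|S\|\le K$, for a constant $K\ge1$. Hence
$$n_-(T(\mathbf p)+Kw^2)\le n_-\big(T(c)^*T(\mathbf q)T(c)\big)\le n_-(T(\mathbf q)).$$
Proposition 2.3, applied to $p_1$ and $p_2$, gives $n_-(T(\mathbf p))\le n_-(T(\mathbf q))+CM$.

The hypotheses are symmetric in $\mathbf p$ and $\mathbf q$, so the reverse inequality also holds. The volume terms agree because $1_{p_1<0}+1_{p_2<0}=1_{q_1<0}+1_{q_2<0}$. ∎

Taking $U_2=\emptyset$ and $p_2=q_2=1$ gives, for regular $p$ and $q$,
$$p\sim q\text{ on }\mathbb T^n\quad\Longrightarrow\quad R(p)=R(q)+O(M). \tag{3.2}$$

We now introduce a model in which changing the energy simply translates the curved part of the zero set. Represent $\xi_n$ in $[-\pi,\pi]$. Fix $\theta\in C^\infty(\mathbb T)$ with $\theta=1$ for $|\xi_n|\le1$, $\theta=0$ for $|\xi_n|\ge2$, and $|\theta'|\le2$. For smooth $b:\mathbb T^{n-1}\to[-\frac14,\frac14]$, put
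$$h_b(\xi)=\sin\big(\xi_n-\theta(\xi_n)b(\xi')\big).$$
The argument of the sine has $\xi_n$-derivative at least $\frac12$. So for $|t|\le\frac14$ the symbols $h_b-\sin t$ and $h_b^t(\xi):=h_b(\xi',\xi_n-t)$ are regular. Modulo $2\pi$ in $\xi_n$,
$$\begin{aligned}\{h_b-\sin t<0\}&=\{-\pi-t<\xi_n<b(\xi')+t\},\\ \{h_b^t<0\}&=\{-\pi+t<\xi_n<b(\xi')+t\}.\end{aligned} \tag{3.3}$$
The zero sets are the boundaries of these sets.

**Lemma 3.3.** We have $R(h_b)=R(h_0)+O(M)$, uniformly over smooth compact families of such functions $b$.

*Proof.* By (3.3), Lemma 3.2 applies to
$$(p_1,p_2)=(h_b-\sin t,\ h_0^t),\qquad(q_1,q_2)=(h_b^t,\ h_0-\sin t),$$
with $U_1=\{|\xi_n|<2\}$ and $U_2=\{|\xi_n|>1\}$. By (3.1), $R(h_b^t)=R(h_b)$ and $R(h_0^t)=R(h_0)$. Therefore, uniformly for $|E|\le\sin\frac14$,
$$R(h_b)-R(h_0)=R(h_b-E)-R(h_0-E)+O(M).$$
The left side does not depend on $E$. Integrate against a fixed smooth probability density supported in this interval, and apply Lemma 3.1. ∎

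*Proof of Theorem 3.* Let $Z=\{p=0\}$. If $Z$ is empty, then $R(p)=0$.

Otherwise, consider a point of $Z$. After translating, permuting and reflecting coordinates, it is the origin and $\partial_np(0)>0$. These operations conjugate $T(p)$ by a unitary and replace Λ by a congruent set, so the lemmas above hold in the new coordinates.

Choose an open box $B=B'\times(-r,r)$ about the point, with $r\le\frac14$, such that
$$\partial_np>0\ \text{ on }\overline B,\qquad \pm p>0\ \text{ on }\overline{B'}\times\{\pm r\}. \tag{3.4}$$
Cover $Z$ by finitely many such boxes $B_1,\dots,B_J$, each with its own coordinates. Choose real $\chi_j\in C_c^\infty(B_j)$ such that $\chi=\sum\chi_j$ equals 1 near $Z$. Put
$$p_\tau=p-\sum_j\tau_j\chi_j,\qquad\tau\in[-\delta,\delta]^J.$$
Fix $\delta>0$ so small that:

* the $p_\tau$ form a regular family and satisfy (3.4) on every box;
* the symbols $p-E$, $|E|\le\delta$, form a regular family, and $p-E\sim p-E\chi$ on $\mathbb T^n$.

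**Claim.** If σ and τ differ only in the $j$-th entry, then $R(p_\tau)=R(p_\sigma)+O(M)$, uniformly in σ and τ.

To prove the claim, work in $B_j=B'\times(-r,r)$. By (3.4), $p_\tau\sim\xi_n-b_\tau(\xi')$ there, where $b_\tau:B'\to(-r,r)$ is jointly smooth.

Let $S'\subset B'$ be the projection of $\operatorname{supp}\chi_j$. Then $b_\tau=b_\sigma$ outside $S'$. By compactness there is $r'<r$ such that $\operatorname{supp}\chi_j\subset S'\times[-r',r']$ and $|b_\tau|\le r'$ on $S'$ for all τ.

Choose $\kappa\in C_c^\infty(B';[0,1])$ equal to 1 on an open set $B''\supset S'$. Put
$$U_1=\mathbb T^n\setminus(S'\times[-r',r']),\qquad U_2=B''\times(-r,r).$$
On $U_1$ we have $p_\tau=p_\sigma$ and, by (3.3), $h_{\kappa b_\sigma}\sim h_{\kappa b_\tau}$. On $U_2$ we have $p_\tau\sim h_{\kappa b_\tau}$ and $h_{\kappa b_\sigma}\sim p_\sigma$. Lemma 3.2 gives
$$R(p_\tau)+R(h_{\kappa b_\sigma})=R(p_\sigma)+R(h_{\kappa b_\tau})+O(M).$$
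By Lemma 3.3, both model terms equal $R(h_0)+O(M)$. This proves the claim.

Now change the $J$ entries from 0 to $E$ one at a time, and then use (3.2). Uniformly for $|E|\le\delta$,
$$R(p)=R(p-E\chi)+O(M)=R(p-E)+O(M).$$
Averaging in $E$ with Lemma 3.1 gives $R(p)=O(M)$. ∎

## 4. Proof of Theorems 1 and 2

### 4.1. Two elementary lemmas

**Lemma 4.1.** For $t\ge1$, $\mu(t)\le(1+(2t)^n)\mu(1)$.

*Proof.* Suppose $1\le d(x)<t$. The segment from $x$ to a nearest point of ℝⁿ∖Ω contains a point $y$ with $d(y)=\frac12$. Then
$$B(y,\tfrac12)\subset B(x,t)\cap\{0<d<1\}.$$
So this intersection has measure at least $2^{-n}\omega_n$. Integrating over such $x$ and using Fubini's theorem gives $2^{-n}(\mu(t)-\mu(1))\le t^n\mu(1)$. ∎

For a measurable set $L$, write $\|f\|_{j,L}^2=\sum_{|\alpha|\le j}\int_L|\partial^\alpha f|^2$.

**Lemma 4.2.** Let $|L|<\infty$ and $\varepsilon>0$. There is a subspace of $H^m(\mathbb R^n)$, of codimension at most $C(n,m,\varepsilon)|L|$, on which $\|f\|_{m-1,L}\le\varepsilon\|f\|_{m,\mathbb R^n}$.

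*Proof.* Consider the map $f\mapsto(1_L\partial^\alpha f)_{|\alpha|<m}$ from $H^m$ to $L^2$. Split it according to the frequencies $|\xi|>r$ and $|\xi|\le r$.

The first part has norm at most $C/r$, which is at most $\varepsilon/2$ for suitable $r$. The second part has squared Hilbert–Schmidt norm at most $Cr^n|L|$, by Plancherel's theorem. So it has at most $4Cr^n|L|/\varepsilon^2$ singular values larger than $\varepsilon/2$. Take the orthogonal complement of the corresponding singular vectors. ∎

### 4.2. Setting

Multiplying $A$ by a constant at least 1, and changing λ accordingly, we may assume $a(\xi)\ge|\xi|^{2m}$. Replacing Ω by λΩ, we may assume $\lambda=1$.

In Theorem 2, the rescaled extension operator has $H^m$-norm at most $\sqrt{m+1}\,C_E$. This is because, for $\lambda\ge1$ and $j\le m$,
$$\lambda^{-2j}\|u\|_{j,\Omega}^2\le\sum_{|\alpha|\le m}\lambda^{-2|\alpha|}\|\partial^\alpha u\|_{L^2(\Omega)}^2 .$$

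We must show that $|N_V(1)-c_A|\Omega||\le C\mu(1)$. Put $\mathfrak q(u)=Q(u)-\|u\|^2$. For functions in $H^m(\mathbb R^n)$ we use the same notation, with integrals over ℝⁿ.

**The lattice set.** Let $\rho=\sqrt n$ and
$$\Lambda=\{k\in\mathbb Z^n:d(k)>\rho\},\qquad\Gamma=\{k\in\Lambda:d(k)\le6\rho\},\qquad\Sigma=\{2\rho\le d\le4\rho\}.$$
The unit cubes centred at the points of Λ lie in Ω and cover $\{d\ge2\rho\}$. Hence Λ is finite and $\{d\ge2\rho\}$ is compact. Also ∂Λ ⊂ Γ. By Lemma 4.1,
$$0\le|\Omega|-\#\Lambda\le\mu(2\rho)\le C\mu(1),\qquad M=\#\Gamma\le\mu(7\rho)\le C\mu(1). \tag{4.1}$$

Assume Λ ≠ ∅ for now, and define $w$ as in Section 2. Every point of Σ is within $\rho/2$ of Γ, so $w\ge c>0$ on Σ. Moreover,
$$\Gamma\text{ separates }\Lambda\text{ and }\{d\le4\rho\},\qquad\Gamma\text{ separates }\mathbb Z^n\setminus\Lambda\text{ and }\{d\ge2\rho\}. \tag{4.2}$$
Indeed, in each case a segment joining the two sets either has an endpoint in Γ or meets Σ.

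**Cut-offs.** Let $\vartheta$ be the convolution of $\frac\pi2 1_{\{d>3\rho\}}$ with a fixed mollifier supported in the ball of radius $\rho/2$. Put $\zeta_1=\sin\vartheta$ and $\zeta_2=\cos\vartheta$. Then:

* $\zeta_1$ is supported in $\{d\ge2\rho\}$;
* $\zeta_2$ and $1-\zeta_1$ are supported in $\{d\le4\rho\}$;
* all derivatives of $\zeta_1,\zeta_2$ of positive order are supported in Σ, with bounds independent of Ω.

**The reference operator.** Identify $\mathbb T^n$ with $[-\pi,\pi]^n$. Fix $p\in C^\infty(\mathbb T^n)$ that equals $a-1$ for $|\xi|\le3$ and is positive elsewhere. It is regular by Euler's identity, and $|\{p<0\}|_{\mathbb T}=c_A$.

Fix $\eta\in C_c^\infty(\{|\xi|<3\};[0,1])$ equal to 1 for $|\xi|\le2$. Let φ be the Schwartz function with $\hat\varphi=\eta$, and define
$$Jv=\sum_kv(k)\varphi(\cdot-k).$$
Then $\widehat{Jv}=\eta\hat v$, and $\widehat{J^*u}=\eta\hat u$ on $[-\pi,\pi]^n$. Lemma 2.1 applies to $\partial^\alpha J$ and to $J^*$.

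Since $\eta^2(a-1)\le p$ on $[-\pi,\pi]^n$,
$$\mathfrak q(Jv)\le\langle p(D)v,v\rangle. \tag{4.3}$$
Next split $a-1=\eta^2(a-1)+(1-\eta^2)(a-1)$. The second term is at least $c(1-\eta^2)^2(1+|\xi|^2)^m$. Hence, for $u\in H^m(\mathbb R^n)$,
$$\mathfrak q(u)\ge\langle p(D)J^*u,J^*u\rangle+c\,\|u-JJ^*u\|_{m,\mathbb R^n}^2. \tag{4.4}$$

### 4.3. Replacing the boundary by a strange term

Define the transplantation maps
$$\mathcal T:\ell^2(\Lambda)\to C_c^\infty(\Omega),\quad\mathcal Tv=\zeta_1Jv,\qquad\qquad\mathcal E:V\to\ell^2(\Lambda),\quad\mathcal Eu=PJ^*(\zeta_1u).$$

**Proposition 4.3.** In the setting of Theorem 1 or Theorem 2, there are constants $K\geq1$ and $C$, with the dependence allowed in that theorem, such that:

(a) For all $v\in\ell^2(\Lambda)$,
$$\mathfrak q(\mathcal Tv)\le\langle(T(p)+Kw^2)v,v\rangle .$$

(b) For all $u$ in a subspace $V'\subset V$ of codimension at most $C\mu(1)$,
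$$\mathfrak q(u)\ge\langle(T(p)-Kw^2)\mathcal Eu,\mathcal Eu\rangle .$$

*Proof of (a).* Let $e=(1-\zeta_1)Jv$. By Lemma 2.1 and (4.2),
$$\|w\,\partial^\alpha Jv\|+\|w^{-1}\partial^\alpha e\|\le C\|wv\|\qquad(|\alpha|\le m).$$
Expanding $\mathfrak q(Jv-e)$ and using the Cauchy–Schwarz inequality gives $\mathfrak q(\mathcal Tv)\le\mathfrak q(Jv)+C\|wv\|^2$. Now apply (4.3).

*Proof of (b).* For $u\in V$, put $u_i=\zeta_iu$. Then $u_1$, extended by zero, lies in $H^m(\mathbb R^n)$.

By Leibniz's rule, $\zeta_i\partial^\alpha u=\partial^\alpha u_i-r_{i\alpha}$ for $|\alpha|=m$. Here $r_{i\alpha}$ is supported in Σ and $\|r_{i\alpha}\|\le C\|u\|_{m-1,\Sigma}$. Using $\zeta_1^2+\zeta_2^2=1$, the identity $u=\zeta_1u_1+\zeta_2u_2$, and the positivity of $A$, we obtain
$$\mathfrak q(u)\ge\mathfrak q(u_1)+\mathfrak q(u_2)-C\Big(\sum_i\|u_i\|_{m,\Sigma}\Big)\Big(\sum_i\|u_i\|_{m-1,\Sigma}\Big). \tag{4.5}$$

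Decompose $u_1=J(v+z)+f$, where
$$v=PJ^*u_1=\mathcal Eu,\qquad z=P^\perp J^*u_1,\qquad f=u_1-JJ^*u_1 .$$
All three depend linearly on $u$. Put
$$X=\|wv\|,\qquad H=\|f\|_{m,\mathbb R^n},\qquad Y=\|u_2\|_{m,\Omega}.$$

Let $0<\varepsilon<1$. The set $L_\varepsilon=\{w>\varepsilon\}$ is a union of $M$ balls whose radius depends only on $n$ and ε. So its measure and its number of lattice points are at most $C_\varepsilon M$. We impose linear conditions on $u$ which ensure that

1. $z=0$ on $L_\varepsilon\cap\mathbb Z^n$;
2. $\|f\|_{m-1,L_\varepsilon}\le\varepsilon H$;
3. $\|u_2\|_{m-1,\Omega}\le\varepsilon Y$.

Properties 1 and 2 need at most $C_\varepsilon M$ conditions, the second by Lemma 4.2.

For property 3, apply Lemma 4.2 to the extension of $u_2$, with $L=\{x\in\Omega:d(x)\le4\rho\}$. In Theorem 1 we extend by zero, since $u_2\in H^m_0(\Omega)$. In Theorem 2 we use the given extension operator and divide ε by its norm.

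By (4.1) and Lemma 4.1, the resulting subspace $V'$ has codimension at most $C_\varepsilon\mu(1)$.

Let $u\in V'$. In the rest of the proof, $c$ and $C$ are independent of ε. Properties 1 and 2 give
$$\|wz\|\le\varepsilon^2\|w^{-1}z\|,\qquad\|w\,\partial^\alpha f\|\le2\varepsilon H\quad(|\alpha|<m).$$
By Lemma 2.1 and (4.2),
$$\|w^{-1}z\|\le C\|wu_1\|\le C(X+\|wz\|+\varepsilon H).$$
For small ε we can absorb the term $\|wz\|$ and obtain
$$\|w^{-1}z\|\le C(X+\varepsilon H). \tag{4.6}$$

We have $|\langle p(D)v,z\rangle|\le CX\|w^{-1}z\|$ and $|\langle p(D)z,z\rangle|\le C\|w^{-1}z\|^2$. So (4.4) and (4.6) give
$$\mathfrak q(u_1)\ge\langle T(p)v,v\rangle+cH^2-C(X+\varepsilon H)^2 .$$
For small ε, property 3 and the positive definiteness of $A$ give
$$\mathfrak q(u_2)\ge cY^2. \tag{4.7}$$
Since $w\ge c$ on Σ, Lemma 2.1(a) and (4.6) also give
$$\|u_1\|_{m,\Sigma}\le C(X+H),\qquad\|u_1\|_{m-1,\Sigma}\le C(X+\varepsilon H).$$

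Substituting these bounds and property 3 in (4.5), we find
$$\mathfrak q(u)\ge\langle T(p)v,v\rangle+c(H^2+Y^2)-C(X+H+Y)(X+\varepsilon H+\varepsilon Y).$$
Fix ε small enough and apply Young's inequality. The right side is then at least $\langle T(p)v,v\rangle-KX^2$, which proves (b). ∎

### 4.4. Conclusion

By Proposition 4.3(a), $\mathcal T$ maps a negative subspace of $T(p)+Kw^2$ injectively to a negative subspace of $\mathfrak q$ in $V$. By (b), $\mathcal E$ maps a negative subspace of $\mathfrak q$ in $V'$ injectively to a negative subspace of $T(p)-Kw^2$. Hence
$$n_-(T(p)+Kw^2)\le N_V(1)\le n_-(T(p)-Kw^2)+C\mu(1).$$

By Proposition 2.3, both indices differ from $n_-(T(p))$ by at most $CM$. By Theorem 3,
$$|n_-(T(p))-c_A\#\Lambda|\le C\,\#\partial\Lambda\le CM.$$
Together with (4.1), this gives
$$|N_V(1)-c_A|\Omega||\le C\mu(1).$$

It remains to treat the case Λ = ∅. Then $d<2\rho$ everywhere, so $|\Omega|\le C\mu(1)$ and $u_2=u$. Imposing property 3 alone gives (4.7), and therefore $N_V(1)\le C\mu(1)$. The same estimate follows.

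Undoing the scaling proves Theorems 1 and 2. ∎

## References

[AH] S. Agmon, L. Hörmander, Asymptotic properties of solutions of differential equations with simple characteristics, *J. Analyse Math.* 30 (1976).

[AL] J. M. Arrieta, P. D. Lamberti, Higher order elliptic operators on variable domains. Stability results and boundary oscillations for intermediate problems, *J. Differential Equations* 263 (2017).

[BI] M. Bronstein, V. Ivrii, Sharp spectral asymptotics for operators with irregular coefficients. I, *Comm. PDE* 28 (2003).

[C] R. Courant, Über die Eigenwerte bei den Differentialgleichungen der mathematischen Physik, *Math. Z.* 7 (1920).

[E] Exact Weyl formula for rectifiable Jordan domains, arXiv:2612.01944.

[FeL] F. Ferraresso, P. D. Lamberti, On a Babuška paradox for polyharmonic operators: spectral stability and boundary homogenization for intermediate problems, arXiv:1911.10965.

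[FrL] R. L. Frank, S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains, *Invent. Math.* (2025), arXiv:2407.11808.

[GK] I. C. Gohberg, M. G. Krein, *Theory and Applications of Volterra Operators in Hilbert Space*, AMS, 1970.

[I1] V. Ivrii, Second term of the spectral asymptotic expansion of the Laplace–Beltrami operator on manifolds with boundary, *Funct. Anal. Appl.* 14 (1980).

[I2] V. Ivrii, Sharp spectral asymptotics for operators with irregular coefficients. II, *Comm. PDE* 28 (2003).

[JL] R. Jiang, F. Lin, Pólya's conjecture up to ε-loss and quantitative estimates for the remainder of Weyl's law, *Comm. Pure Appl. Math.* (2026), arXiv:2507.04307.

[L] M. L. Lapidus, Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl–Berry conjecture, *Trans. AMS* 325 (1991).

[LS] A. Laptev, Yu. Safarov, Szegő type limit theorems, *J. Funct. Anal.* 138 (1996).

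[NS] Yu. Netrusov, Yu. Safarov, Weyl asymptotic formula for the Laplacian on domains with rough boundaries, *Comm. Math. Phys.* 253 (2005), arXiv:math/0310093.

[S] R. Seeley, A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain of ℝ³, *Adv. Math.* 29 (1978); An estimate near the boundary for the spectral function of the Laplace operator, *Amer. J. Math.* 102 (1980).

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[SV] Yu. Safarov, D. Vassiliev, *The Asymptotic Distribution of Eigenvalues of Partial Differential Operators*, AMS, 1997.

[TW] Tang, Wang, Strict Dirichlet Pólya inequality for simply connected planar domains, arXiv:2610.13139.

[ZZTA] P. Zizler, R. A. Zuidwijk, K. F. Taylor, S. Arimoto, A finer aspect of eigenvalue distribution of selfadjoint band Toeplitz matrices, *SIAM J. Matrix Anal. Appl.* 24 (2002).
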